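\documentclass[12pt]{article}
\usepackage{amsfonts,amsmath,amsthm,amssymb,fullpage}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathcal{P}}
\DeclareMathOperator{\osc}{osc}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title{$L^p$ Sobolev regularity for Radon transforms over hypersurfaces and the growth of sublevel sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In [G1], Greenblatt expressed the Sobolev smoothing of a class of translation-invariant averages through the growth rate of sublevel sets. We prove a theorem of this kind for all smooth Radon transforms over hypersurfaces, without translation invariance and with no restriction on the corank. The only hypothesis is a sublevel set estimate, with exponent $\sigma$, for one projection of the canonical relation. For $\sigma\le 1$ the resulting range of estimates is best possible up to its boundary, and on $L^2$ it gives any gain below $\sigma/2$ derivatives. We show that this gain can fail for every rational $\sigma>1$.
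\end{abstract}

\section{Background and the statement of Theorem 1.1.}

Let $m,n\ge1$. We write points of $\R^{m+1}$ as $(y,z)$ and points of $\R^{n+1}$ as $(x,u)$, with $z,u\in\R$. Let $\psi(x,y,z)$ be a smooth real-valued function near the origin with $\psi(0)=0$ and $\partial_z\psi(0)\ne0$, and solve the equation $u=\psi(x,y,z)$ as $z=\phi(x,u,y)$. We study the operator
\[Tf(x,u)=\int_{\R^m}f(y,\phi(x,u,y))\,K(x,u,y)\,dy,\tag{1.1}\]
where $K$ is smooth and supported in a small neighborhood of the origin. Every generalized Radon transform of codimension one has this form in suitable local coordinates.

Put $\Gamma_{x,u}(y)=(\nabla_x\psi)(x,y,\phi(x,u,y))$. The vector $(-\Gamma_{x,u}(y),1)$ is normal at $(x,u)$ to the set of parameters whose hypersurface passes through $(y,\phi(x,u,y))$. So the level sets of $\Gamma_{x,u}$ are the fibers of the left projection of the canonical relation of $T$. We assume that there are $\sigma,C>0$ and a neighborhood $U$ of the origin in $\R^m$ such that
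\[|\{y\in U:|\Gamma_{x,u}(y)-\zeta|<\epsilon\}|\le C\epsilon^{\sigma}\tag{1.2}\]
for all $(x,u)$ near the origin, all $\zeta\in\R^n$ and all $\epsilon>0$. Nothing is assumed about the rank of $D\Gamma_{x,u}$ or about the other projection. Define
\[v_\sigma=\Big({\sigma\over1+\sigma},{\sigma\over1+\sigma}\Big)\quad(\sigma\le1),\qquad v_\sigma=\Big({1\over2},{\sigma+1\over4}\Big)\quad(\sigma\ge1),\]
and let $\Delta_\sigma$ be the open triangle with vertices $(0,0)$, $(1,0)$ and $v_\sigma$.

\begin{theorem} Let $T$ be as in $(1.1)$.

\noindent{\bf 1)} Suppose that $(1.2)$ holds and the support of $K$ is sufficiently small. Then $T$ is bounded from $L^p(\R^{m+1})$ to $L^p_\beta(\R^{n+1})$ whenever $({1\over p},\beta)\in\Delta_\sigma$.

\noindent{\bf 2)} For each rational $\sigma\in(0,1]$ there is a polynomial $\psi$ satisfying $(1.2)$ with the following property. If $K\ge0$, $K(0)>0$, $1<p<\infty$, $\beta>0$, and $T$ is bounded from $L^p$ to $L^p_\beta$, then $({1\over p},\beta)$ lies in the closure of $\Delta_\sigma$.

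\noindent{\bf 3)} For each rational $\sigma>1$ there is a polynomial $\psi$ satisfying $(1.2)$ with the following property. If $K\ge0$, $K(0)>0$, and $T$ is bounded from $L^2$ to $L^2_\beta$, then $\beta\le{2\sigma+1\over6}$, which is less than ${\sigma\over2}$.
\end{theorem}

When $\sigma\le1$, the range in part 1 is $0<\beta<\min({1\over p},{\sigma\over p'})$. On $L^2$ this is the gain $\sigma/2$ suggested by formal symbol calculus, since the symbol of a dyadic piece of $TT^*$ is controlled by the measures in $(1.2)$. Parts 1 and 3 together show that $\sigma=1$ is the exact threshold for this prediction.

The adjoint of $T$ is again of the form $(1.1)$, with the roles of $(x,u)$ and $(y,z)$ exchanged. Information about both projections can therefore be combined.

\begin{corollary}
Suppose that $T$ satisfies $(1.2)$ with exponent $\sigma\le1$, and that $T^*$ satisfies it with exponent $\sigma^*\le1$. Then $T$ is bounded from $L^p$ to $L^p_\beta$ for $({1\over p},\beta)$ in the interior of the convex hull of $(0,0)$, $(1,0)$, $v_\sigma$ and $({1\over1+\sigma^*},{\sigma^*\over1+\sigma^*})$.
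\end{corollary}

The sharpness in part 2 concerns the class of operators satisfying $(1.2)$. We do not determine the optimal range for each individual operator, and we prove no endpoint estimates. For $\sigma>1$ we only locate the best $L^2$ gain for the class between ${\sigma+1\over4}$ and ${2\sigma+1\over6}$. In higher codimension our results are limited to the $L^2$ estimate of Example 3.

\medskip
\noindent{\bf Example 1.}

Let $m=n=1$. If the $h$th derivative of $\Gamma_{0,0}$ is nonzero at the origin, then $(1.2)$ holds with $\sigma=1/h$. If $T^*$ satisfies the same condition with $h^*$ in place of $h$, and $hh^*>1$, then Corollary 1.2 gives every $L^2$ gain below ${h+h^*-2\over2(hh^*-1)}$. In this case our results reduce to non-endpoint estimates known from [Se1] and [Se2].

\medskip
\noindent{\bf Example 2.}

If $\psi=z+S(x-y)$, then $T$ is a localized average over the graph of $S$. Both $\sigma$ and $\sigma^*$ are then the uniform sublevel set exponent of the Gauss map $\nabla S$. For $\sigma\le1$, Corollary 1.2 gives the trapezoid $\beta<\min({1\over p},{1\over p'},{\sigma\over1+\sigma})$. As in [G1], the gain is independent of $p$ in an interval around $2$.

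\medskip
\noindent{\bf Example 3.}

Let $\psi=z+\Phi(x,y)$, so that $\Gamma_{x,u}=\nabla_x\Phi(x,\cdot)$. Apply part 1 to functions $e^{i\lambda z}f_0(y)$, cut off in $z$. This shows that an oscillatory integral operator with phase $\lambda\Phi$ has $L^2$ norm $O(\lambda^{-\beta})$ for all $\beta<\min({\sigma\over2},{\sigma+1\over4})$. The constant depends on $\Phi$ only through $(1.2)$ and finitely many derivatives. Taking the Fourier transform in $u$, one gets the same $L^2$ gain for the operators
\[\int f(y,u-S(x,y))K(x,y)\,dy,\qquad u\in\R^k,\]
of any codimension $k$, provided that $(1.2)$ holds for $\Phi=\omega\cdot S$ uniformly over unit vectors $\omega$.

\medskip
\noindent{\bf Some history.}

For translation-invariant operators, the link between sharp Sobolev smoothing and sublevel set growth is developed in [G1] and [G2] by resolution of singularities. Without translation invariance, the nondegenerate case goes back to H\"ormander [H]. Curves in the plane are well understood through the work of Phong and Stein [PhS1] [PhS2] and of Seeger [Se1] [Se2]. The paper [Se2] also treats higher dimensions under finite type conditions. Such conditions measure orders of vanishing, while $(1.2)$ also registers the number of directions in which $\Gamma_{x,u}$ varies. For instance, $y_1^{2h}+\dots+y_m^{2h}$ vanishes to order $2h$ for every $m$, but has $\sigma=m/2h$ when $m\le2h$.

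Estimates that use only one projection were proved by Greenleaf and Seeger for folds [GS1] and cusps [GS2]. See also [Co], [PrS] and the survey [GS3]. These results concern singularities of corank one. For folds and cusps the $L^2$ gain is exactly $\sigma/2$, even though $\sigma>1$ when $m=n>1$, and our theorem does not contain those cases. Part 3 shows that this pattern breaks down in higher corank. For higher corank there are results under rank conditions [Gr], and for special homogeneous or product phases [GPT] [LT] [X].

Our proof borrows several ideas. Counting the cubes that meet a variety, in order to limit the number of cells that a wave packet enters, comes from [W] and [Gu]. Uniform semialgebraic geometry was used in place of resolution of singularities, for scalar oscillatory integrals, in [BGZZ]. The use of sums of even powers to make real sublevel sets small, in part 3, follows an example of Varchenko [V].

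\section{The proof of part 1 of Theorem 1.1.}

\subsection{Overview of argument.}

Fix a frequency $\lambda$. After a Taylor approximation, each point $(y,z)$ determines a polynomial $P(x)=\lambda\psi(x,y,z)$, and $Tf$ is a superposition of waves carried by the graphs of these polynomials. The operator is thus described by a measure $\nu$ on a finite-dimensional space of polynomials.

Given a cube $Q$ in the $x$ variable, we split $\nu$ into two kinds of pieces. Pieces of the first kind are concentrated near a few points or a few curves, and are estimated directly through $(1.2)$. Pieces of the second kind are spread along long line segments. These break into wave packets, each of which enters only $O(K^{n-1})$ of the $K^n$ subcubes of $Q$. This gains a factor $K^{-1}$, and we repeat the argument on the subcubes. The splitting depends on $Q$ but not on $x\in Q$, so no stratification of the canonical relation by rank is needed.

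Writing $\delta_0(u-\psi)$ as a Fourier integral and decomposing dyadically, we express $T$ as a smoothing operator plus the sum over $\lambda=2^j$ of operators
\[T_\lambda f(x,u)=\lambda\iiint e^{i\lambda\tau(u-\psi(x,y,z))}a(x,u,y,z,\tau)f(y,z)\,d\tau\,dy\,dz.\tag{2.1}\]
Here $a\in C_c^\infty$ vanishes near $\tau=0$. For every such amplitude and every $\epsilon>0$ we will prove
\[\|T_\lambda\|_{L^p\to L^p}\le C\lambda^\epsilon(\lambda^{-1/p}+\lambda^{-\sigma/p'})\qquad(2\le p<\infty),\tag{2.2}\]
\[\|T_\lambda\|_{L^2\to L^2}\le C\lambda^{\epsilon-(\sigma+1)/4}\qquad(\sigma\ge1).\tag{2.3}\]
The constants involve finitely many derivatives of $a$.

These estimates imply part 1. The kernel of $T_\lambda$ is $O(\lambda(1+\lambda|u-\psi|)^{-2})$, so $T_\lambda$ is uniformly bounded on $L^1$ and $L^\infty$. Interpolate with $(2.2)$ at $p=1+1/\sigma$ if $\sigma\le1$, and with $(2.3)$ if $\sigma>1$. This gives $\|T_\lambda\|_{L^p\to L^p}\le C\lambda^{-\beta}$ on $\Delta_\sigma$. A derivative of order $j$ of $T_\lambda f$ is $\lambda^j$ times an expression of the form $(2.1)$. Hence the norms from $L^p$ to $L^p_\beta$ are summable over $\lambda$ at each point of the open triangle.

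Corollary 1.2 follows in the same way. Indeed $u-\psi$ is a nonvanishing smooth multiple of $\phi-z$, so after rescaling $\tau$ the operator $T_\lambda^*$ has the form $(2.1)$ associated with $T^*$.

\subsection{An estimate for measures on a space of polynomials.}

Fix $p\ge2$ and a function $k(u)=\int e^{i\tau u}\chi(\tau)\,d\tau$ with $\chi\in C_c^\infty(\R\setminus\{0\})$. Let $\PP$ be the space of real polynomials of degree at most $D$ on $\R^n$, and let $N=\dim\PP$. For a cube $Q$ with center $x_Q$ and side $\ell(Q)$, let $\|P\|_Q$ be the Euclidean norm of the coefficients of $P(x_Q+\ell(Q)\,\cdot)$. It is comparable to $\sup_Q|P|$. Open balls in this norm are denoted by $B_Q(P,r)$.

For a finite measure $\mu$ on $\PP$, define
\[G_\mu F(x,u)=\iint k(u-P(x)-t)F(P,t)\,dt\,d\mu(P).\]
Let $A(\mu,Q,H)$ be the least constant such that
\[{1\over|Q|}\int_Q\int_\R|G_\mu F|^p\,du\,dx\le A(\mu,Q,H)\iint|F|^p\,dt\,d\mu\]
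for all $F$ that vanish when $|t|>H$. If $\mu$ is the image of a measure on another space, the same inequality holds for functions $F$ on that space, as one sees by taking conditional expectations. The quantity $A$ increases with $\mu$ and $H$, and
\[A(\mu,Q,H)\le C\mu(\PP)^{p-1},\qquad A\Big(\sum_{i=1}^J\mu_i,Q,H\Big)\le J^p\max_iA(\mu_i,Q,H).\tag{2.4}\]

Now let $Q_0\subset\R^n$ and $W\subset\R^d$ be cubes of side at most $1$. Let $w\mapsto P_w$ be a polynomial map of degree at most $D$ from $W$ to $\PP$, with $\|P_w\|_{Q_0}\le\lambda^2$. Let $\nu$ be the image of the measure $\lambda\,dw$, and put
\[M(Q)=\sup_{P\in\PP}\nu(B_Q(P,1)).\]

\begin{proposition}
Let $\epsilon>0$, $B\ge1$ and $\lambda^{-B}\le\ell_0\le\ell(Q_0)$. Then
\[\ell(Q_0)A(\nu,Q_0,1)\le C\lambda^\epsilon\Big(\lambda^{-B}+\sup_{\ell(Q)\ge\ell_0}\ell(Q)M(Q)^{p-1}+\sup_{\lambda^{-\epsilon}\ell_0\le\ell(Q)\le\ell_0}\ell(Q)A(\nu,Q,\lambda^\epsilon)\Big).\]
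The suprema are over cubes $Q\subset Q_0$, and $C$ depends only on $n,d,D,p,k,B,\epsilon$.
\end{proposition}

We may assume that $\lambda$ is large. Throughout the proof, constants and complexities of semialgebraic sets are called bounded if they depend only on the parameters just listed. We use the following standard facts; see [BCR] and [D].
\begin{itemize}
\item Projections, closures and other first-order operations preserve bounded complexity.
\item A subset of a line with bounded complexity has boundedly many components.
\item For nonempty $Y$ one has $\dim(\overline Y\setminus Y)<\dim Y$.
\item A set of dimension $j$ is the union of a set of smaller dimension and boundedly many graphs of $C^2$ semialgebraic maps $g$. Each $g$ is defined on an open subset of a coordinate $j$-plane and satisfies $|Dg|\le C$.
\end{itemize}
For the last fact, one divides the smooth part according to the coordinate projection with the largest Jacobian on the tangent space, and applies cell decomposition.

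\subsection{Four lemmas.}

The first lemma allows us to move a measure a short distance in $\PP$.

\begin{lemma}
Let $r\ge1$, and suppose that $\mu_1(B_Q(P,1))\le c\,\mu_2(B_Q(P,r))$ for $\mu_1$-almost every $P$. Then for every cube $Q'\subset Q$,
\[A(\mu_1,Q',H)\le Cr^{C_0}c^{p-1}A(\mu_2,Q',H),\]
where $C_0$ depends only on $n$, $N$ and $p$.
\end{lemma}

\begin{proof}
For $\|R\|_Q\le r$, multiply $e^{-i\tau R(x)}$ by a cutoff equal to $1$ on $Q\times\operatorname{supp}\chi$, and expand in a Fourier series. For $x\in Q$ and $P'\in B_Q(P,r)$ this gives
\[k(u-P(x))=\sum_{\alpha\in\mathbb Z^{n+1}}c_\alpha(P-P')\,e_\alpha(x)\,k(u+b_\alpha-P'(x)),\]
where $|e_\alpha|=1$, $b_\alpha\in\R$ and $|c_\alpha|\le Cr^{n+2}(1+|\alpha|)^{-n-2}$. Average over $P'\in B_Q(P,r)$ with respect to $\mu_2$. We obtain $G_{\mu_1}F(x,u)=\sum_\alpha e_\alpha(x)G_{\mu_2}F_\alpha(x,u+b_\alpha)$, where
\[F_\alpha(P',t)=\int_{B_Q(P',r)}c_\alpha(P-P')F(P,t)\,{d\mu_1(P)\over\mu_2(B_Q(P,r))}.\]
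The ball $B_Q(P',r)$ is a union of $O(r^N)$ sets of diameter less than $1$. On each of them the integral of $\mu_1(B_Q(P,1))^{-1}d\mu_1(P)$ is at most $1$. So the measure in the last display has total mass at most $Ccr^N$. By H\"older's inequality and Fubini's theorem,
\[\iint|F_\alpha|^p\,dt\,d\mu_2\le\sup|c_\alpha|^p(Ccr^N)^{p-1}\iint|F|^p\,dt\,d\mu_1.\]
Summing over $\alpha$ proves the lemma.
\end{proof}

The second lemma splits $\nu$ according to its density at unit scale.

\begin{lemma}
Let $Q\subset Q_0$. One can write $\nu=\nu_0+\sum_{i\ge1}\nu_i$, with $O((\log\lambda)^d)$ terms and $\nu_0(\PP)\le\lambda^{-B-1}$, so that the following holds. For each $i\ge1$ there are a nonempty semialgebraic set $Y_i$ of bounded complexity, carrying $\nu_i$, and a number $m_i>0$, such that
\[\nu(B_Q(P,1))\ge m_i\ \text{ for }P\in Y_i,\qquad\nu(B_Q(P,1))\le C(\log\lambda)^dm_i\ \text{ for $\nu_i$-a.e. }P.\]
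\end{lemma}

\begin{proof}
Put $B'=B+2N+3$, and let $\rho=(\rho_1,\dots,\rho_d)$ range over $d$-tuples of powers of $2$ in $[\lambda^{-B'},1]$. Let $E_d=\{(P,w):w\in W,\ \|P_w-P\|_Q<1\}$. Recursively, let $E_{l-1}$ be the set of $(P,w_1,\dots,w_{l-1})$ whose fiber in $E_l$ has length at least $\rho_l$. The fibers consist of boundedly many intervals, so this is a first-order condition. Thus $Y_\rho=E_0$ is semialgebraic of bounded complexity.

Put $m_\rho=\lambda\rho_1\cdots\rho_d$. By Fubini's theorem, $\nu(B_Q(P,1))\ge m_\rho$ on $Y_\rho$. Integrating one variable at a time, and rounding each length to a power of $2$, we also get
\[\nu(B_Q(P,1))\le2^d\sum_\rho m_\rho1_{Y_\rho}(P)+C\lambda^{1-B'}.\]
So for each $P$ there are two possibilities. Either $P\in Y_\rho$ for some $\rho$ with $\nu(B_Q(P,1))\le C(\log\lambda)^dm_\rho$, or $\nu(B_Q(P,1))\le C\lambda^{1-B'}$. The support of $\nu$ is covered by $O(\lambda^{2N})$ balls of radius $1/2$, so the points of the second kind have total mass at most $\lambda^{-B-1}$. Divide the remaining points among the sets $Y_\rho$.
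\end{proof}

In the third lemma, distances are measured in $\|\cdot\|_Q$, and $3I$ is the segment with the same center and direction as $I$ and three times its length.

\begin{lemma}
Let $Y\subset\PP$ be a bounded semialgebraic set of bounded complexity and of dimension at most $j$, where $j\ge1$, and let $L\ge1$. There are a semialgebraic set $Y'\subset\overline Y$ of bounded complexity and dimension at most $j-1$, and finitely many segments $I$ of length $L$ with unit directions $R_I$, such that:

\noindent(a) Each point of $Y$ is within $C$ of some $I$, or within $CL^2$ of $Y'$.

\noindent(b) Each point of each $3I$ is within $C$ of $Y$, and each unit ball meets at most $C$ of the segments $3I$.

\noindent(c) If $j\ge2$, then $R_I(x_Q)=0$ for all $I$.

\noindent(d) If $j=1$, then to each $I$ corresponds a $C^2$ arc $\gamma_I\subset Y$ of length at least $L$. The set $I\cup\gamma_I$ has diameter at most $CL$, and the unit tangent of $\gamma_I$ is within $C/L$ of $R_I$. The arcs have bounded overlap.
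\end{lemma}

\begin{proof}
It suffices to treat one graph of a $C^2$ map $g$, over an open set $V\subset\R^j$, with $|Dg|\le C$. For each component $g_c$, consider the open set $V_{abc}\subset V$ on which $|\partial_a\partial_bg_c|>L^{-2}$. Since $\partial_bg_c$ is bounded, $V_{abc}$ contains no segment longer than $CL^2$ in the direction $e_a$. Let $Z$ be the union of the boundaries of $V$ and of the sets $V_{abc}$. Let $Y'$ be the part of the closure of the graph that lies over $Z$. Then $\dim Y'\le j-1$.

Let $C_1$ be a large constant and let $v\in V$. Suppose first that $\operatorname{dist}(v,Z)\le C_1L^2$. The segment from $v$ to a nearest point of $Z$ lies in $V$, apart from its endpoint, and $g$ is Lipschitz along it. So $(v,g(v))$ is within $CL^2$ of $Y'$.

Otherwise the ball of radius $C_1L^2$ about $v$ lies in $V$. It cannot be contained in any $V_{abc}$, so it is disjoint from all of them. Take the cubes $q$ of a grid of side $L$ that contain a point $v$ of this second kind. On a large fixed dilate of $q$, the graph stays within $C$ of an affine $j$-plane $\Pi_q$, and its tangent planes make an angle $O(1/L)$ with $\Pi_q$.

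Choose a direction in $\Pi_q$. When $j\ge2$, choose it in the kernel of the linear functional $R\mapsto R(x_Q)$. Take a unit-spaced lattice of lines in $\Pi_q$ with this direction, cut them into segments of length $L$, and keep the segments that pass within $C$ of the graph over $q$. Properties (a), (b) and (c) follow, because the dilates of the cubes $q$ have bounded overlap. For (d), let $\gamma_I$ be the graph over $q$.
\end{proof}

For the last lemma, divide $Q$ into $K^n$ equal cubes $Q'$, and write $\osc_{Q'}R=\sup_{Q'}R-\inf_{Q'}R$. Comparing coefficients shows that
\[\sup_{Q'}|R|\ge cK^{-D}\sup_Q|R|,\qquad\osc_{Q'}R\ge cK^{-D}\osc_QR\qquad(R\in\PP).\tag{2.5}\]

\begin{lemma}
Let $R\in\PP$ be nonconstant and let $C_2\ge1$. At most $CK^{n-1}$ of the cubes $Q'$ satisfy $|R(x_{Q'})|\le C_2\osc_{Q'}R$, where $C$ depends only on $n$, $D$ and $C_2$.
\end{lemma}

\begin{proof}
Rescale $Q$ to a unit cube. At each point $x$ of such a cube $Q'$, Taylor's formula gives $|R(x)|\le C\max_{\alpha\ne0}K^{-|\alpha|}|\partial^\alpha R(x)|$, and the right side is positive. Passing from $R$ to $\partial^\alpha R$ one derivative at a time, we find a nonzero derivative $S$ of $R$, possibly $R$ itself, and an index $i$ with $|\partial_iS(x)|\ge cK|S(x)|$.

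For a nonzero polynomial $S$ of one variable, $|S'/S|$ is at most the sum of the reciprocal distances to its complex zeros. So $|S'|\ge cK|S|$ holds only on a set of length $O(1/K)$. By Fubini's theorem, the cubes in question have total volume $O(1/K)$.
\end{proof}

\subsection{The proof of Proposition 2.1.}

We first estimate a measure that is spread along segments.

\begin{lemma}
Let $K$ be an integer with $K\ge\lambda^c$ for a fixed $c>0$, and put $L=K^{D+1}$. Apply Lemma 2.4 to a set $Y$ of diameter $O(\lambda^2)$. Let $\mu$ and $\tilde\mu$ be the sums of the arclength measures on the segments $I$ and $3I$ respectively. Then for $H\ge L$,
\[A(\mu,Q,H)\le CK^{-1}\max_{Q'}A(\tilde\mu,Q',CH)+CH^{2p}.\]
\end{lemma}

\begin{proof}
{\it The case $j\ge2$.} Parametrize a segment $I$ as $P_I+sR$, where $R=R_I$ and $|s|\le L/2$. Write $F_I(s,t)$ for the restriction of $F$ to it. The contribution of $I$ to $G_\mu F(x,u)$ is
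\[\int e^{i\tau(u-P_I(x))}\chi(\tau)\widehat{F_I}(\tau R(x),\tau)\,d\tau.\tag{2.6}\]
Since $\|R\|_Q=1$ and $R(x_Q)=0$, the number $\omega=\osc_{Q'}R$ is at least $cK^{-D}$, by $(2.5)$. Let $\tilde\chi\in C_c^\infty(\R\setminus\{0\})$ equal $1$ on the support of $\chi$. Let $\eta\in C_c^\infty(\R)$ equal $1$ on a large interval about $0$. Consider the Fourier multiplier
\[m_{Q'}(\xi,\tau)=\tilde\chi(\tau)\,\eta\Big({\xi-\tau R(x_{Q'})\over\omega}\Big).\]
It equals $1$ at $(\tau R(x),\tau)$ when $x\in Q'$ and $\chi(\tau)\ne0$. So for $x\in Q'$, the expression $(2.6)$ is unchanged if $F_I$ is replaced by $m_{Q'}(D)F_I$.

If $m_{Q'}(\xi,\tau)\ne0$, then $|R(x_{Q'})-\xi/\tau|\le C\osc_{Q'}R$. By Lemma 2.5, applied to $R-\xi/\tau$, the supports of the multipliers overlap at most $CK^{n-1}$ times. Their kernels are $\omega\check\eta(\omega s)\check{\tilde\chi}(t+sR(x_{Q'}))$, which are uniformly bounded in $L^1$. Interpolating between $L^2$ and $L^\infty$ gives
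\[\sum_{Q'}\|m_{Q'}(D)F_I\|_p^p\le CK^{n-1}\|F_I\|_p^p.\tag{2.7}\]

We have $\omega L\ge cK$. Truncating the kernels to $|s|\le L$, $|t|\le CL$ therefore changes them by $O(\lambda^{-E})$ in $L^1$, for every $E$. Let $F_{I,Q'}$ be the convolution of $F_I$ with the truncated kernel. It satisfies $(2.7)$ as well, and is supported in $3I\times[-CH,CH]$. By (b), $\mu(\PP)=O(\lambda^{2N})$. So Minkowski's inequality shows that the truncation errors contribute at most $C\iint|F|^p\,dt\,d\mu$ to the average of $\int|G_\mu F|^p\,du$ over $Q$. The main terms contribute at most
\[CK^{-n}\sum_{Q'}A(\tilde\mu,Q',CH)\sum_I\|F_{I,Q'}\|_p^p\le CK^{-1}\max_{Q'}A(\tilde\mu,Q',CH)\iint|F|^p\,dt\,d\mu.\]

\noindent{\it The case $j=1$.} Call $I$ bad for $Q'$ if $|R_I(x_{Q'})|\le2\osc_{Q'}R_I$, and good otherwise. By Lemma 2.5, each $I$ is bad for at most $CK^{n-1}$ cubes. (A constant $R_I$ is bad for none.) Hence the bad segments contribute at most $CK^{-1}\max_{Q'}A(\mu,Q',H)\iint|F|^p$.

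Fix $x\in Q'$, and let $\mu'$ be the part of $\mu$ on the segments that are good for $Q'$. For these, $|R_I(x)|\ge cK^{-D}$ by $(2.5)$. By (d), the derivative of $P\mapsto P(x)$ along $\gamma_I$ then has size at least $cK^{-D}/2$. This function takes almost every value a bounded number of times on $Y$, because $Y$ is semialgebraic of dimension one. The change of variables formula and (d) now give
\[\mu'\{P:P(x)\in J\}\le CK^D(|J|+L)\]
for every interval $J$. Put $h(t)=1+t^2/H^2$. It follows that $\int h(u-P(x))^{-p'}d\mu'(P)\le CK^DH$ for all $u$.

Let $g(P,\cdot)=k*F(P,\cdot)$. Since $F$ vanishes for $|t|>H$ and $k$ decays rapidly, $\|hg(P,\cdot)\|_p\le C\|F(P,\cdot)\|_p$. By H\"older's inequality,
\[|G_{\mu'}F(x,u)|^p\le(CK^DH)^{p-1}\int\big|h(u-P(x))\,g(P,u-P(x))\big|^p\,d\mu'(P).\]
Integrate in $u$ and use $K^D\le H$.
\end{proof}

We can now prove the proposition, taking $\epsilon<1$. Let $\theta>0$ be small in terms of $\epsilon,n,D,p$. For $1\le j\le N$ put
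\[K_j=\lfloor\lambda^{\theta^j}\rfloor,\qquad L_j=K_j^{D+1}.\]
Fix a cube $Q\subset Q_0$ and a number $H$ with $L_1\le H\le\lambda^\theta L_1$. Decompose $\nu$ by Lemma 2.3. The piece $\nu_0$ is negligible, by $(2.4)$.

Fix $i\ge1$, and note that $m_i\le M(Q)$. Starting from $Y^{N}=Y_i$, apply Lemma 2.4 to $Y^j$ with $L=L_j$, and call the resulting lower-dimensional set $Y^{j-1}$. Let $\mu_j$ and $\tilde\mu_j$ be the corresponding measures on segments. All the sets $Y^j$ lie in $\overline{Y_i}$, and $Y^0$ has boundedly many points.

Put $r_N=C$, and $r_j=CL_{j+1}^2$ for $j<N$. By (a), we can write $\nu_i=\sum_{j=0}^N\nu_{ij}$ with the following properties. The measure $\nu_{i0}$ lives within $r_0$ of $Y^0$. For $j\ge1$, we have $\mu_j(B_Q(P,r_j))\ge1$ for $\nu_{ij}$-almost every $P$.

The mass of $\nu_{i0}$ is at most $Cr_0^NM(Q)$, so $(2.4)$ gives
\[A(\nu_{i0},Q,H)\le C(r_0^NM(Q))^{p-1}.\]
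For $j\ge1$ we apply Lemma 2.2 twice. The upper bound in Lemma 2.3 gives
\[A(\nu_{ij},Q,H)\le Cr_j^{C_0}\big((\log\lambda)^dm_i\big)^{p-1}A(\mu_j,Q,H).\]
The lower bound in Lemma 2.3, together with (b), gives
\[A(\tilde\mu_j,Q',H')\le Cm_i^{1-p}A(\nu,Q',H')\]
for all cubes $Q'\subset Q$ and all $H'$. Lemma 2.6 connects these two estimates, and the powers of $m_i$ cancel in its first term.

If $\theta$ is small enough, then $r_j^{C_0}\le CK_j^{\epsilon/2}$ for $j\ge1$. Also $H^{2p}$, $r_0^{Np}$ and $r_0^{C_0}$ are then all at most $\lambda^{\epsilon/3}$. Sum over $i$ and $j$ using $(2.4)$, and absorb the constants and logarithms. We get
\[A(\nu,Q,H)\le\lambda^{-B}+\lambda^\epsilon M(Q)^{p-1}+\max_{Q'}\Big({\ell(Q')\over\ell(Q)}\Big)^{1-\epsilon}A(\nu,Q',CH),\tag{2.8}\]
where the maximum is over subcubes of side $\ell(Q)/K_j$, $1\le j\le N$.

Multiply $(2.8)$ by $\ell(Q)^{1-\epsilon}$ and iterate. Start from $Q=Q_0$ and $H=L_1$, and stop as soon as $\ell(Q)\le\ell_0$. Each step reduces the side by a factor between $K_N$ and $\lambda^\theta$. So the number of steps is bounded, $H$ stays below $\lambda^\theta L_1\le\lambda^\epsilon$, and the final cubes have side at least $\lambda^{-\theta}\ell_0$. Since $\ell(Q)^{-\epsilon}\le\lambda^{(B+1)\epsilon}$ throughout, the proposition follows on replacing $\epsilon$ by $\epsilon/(B+2)$. \qed

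\subsection{The end of the proof of part 1 of Theorem 1.1.}

It remains to prove $(2.2)$ and $(2.3)$. Write $w=(y,z)$ and $d=m+1$. Fix $B\ge p+\sigma+1$ and a small $\delta>0$. At the cost of a factor $\lambda^{(n+d)\delta}$, we may restrict $x$ and $w$ to cubes $Q_0$ and $W$ of side $\lambda^{-\delta}$.

Choose $D$, depending on $\delta$ and $B$, so that the Taylor polynomial $\tilde\psi$ of degree $D$ approximates $\psi$ to within $\lambda^{-B-2}$ in $C^1(Q_0\times W)$. Replacing $\psi$ by $\tilde\psi$ changes the operator by $O(\lambda^{-B})$ in norm.

Expand $a$ in a Fourier series in all its variables. The exponentials in $(x,u)$ and in $w$ do not affect $L^p$ norms, and those in $\tau$ only translate $u$. We may thus assume that $a=\chi_1(\tau)$ with $\chi_1\in C_c^\infty(\R\setminus\{0\})$. Let $\rho$ be the indicator function of an interval about $0$, so short that $\hat\rho$ does not vanish on the support of $\chi_1$. Put $\chi=\chi_1/\hat\rho$ and $P_w(x)=\lambda\tilde\psi(x,w)$. Then
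\[T_\lambda f(x,u/\lambda)=\iint k(u-P_w(x)-t)f(w)\rho(t)\,dt\,\lambda\,dw.\]
Consequently the $p$th power of the norm of the localized operator is at most $C\ell(Q_0)A(\nu,Q_0,1)$.

Next we estimate $M(Q)$, writing $\ell=\ell(Q)$. If $P_w$ lies in a given unit ball $B_Q(P,1)$, then $\psi(x_Q,w)$ lies in a fixed interval of length $C/\lambda$, and $\nabla_x\psi(x_Q,w)$ lies in a fixed ball of radius $C/(\lambda\ell)$. Change variables from $z$ to $u=\psi(x_Q,y,z)$, and apply $(1.2)$ for each $u$. This gives
\[M(Q)\le C\min(1,(\lambda\ell)^{-\sigma}).\tag{2.9}\]

To prove $(2.2)$, apply Proposition 2.1 with $\ell_0=\lambda^{-p}$. By $(2.4)$, the last supremum is at most $C\lambda^{-p}\lambda^{p-1}=C\lambda^{-1}$. By $(2.9)$, the first is at most $C\max(\lambda^{-1},\lambda^{-\sigma(p-1)})$. Since $\delta$ and $\epsilon$ are arbitrary, taking $p$th roots gives $(2.2)$.

To prove $(2.3)$, take $p=2$ and $\ell_0=\lambda^{-1/2}$. Since $\sigma\ge1$, the first supremum is at most $C\lambda^{-(\sigma+1)/2}$. For the second, let $\ell(Q)\le\ell_0$, and rescale $Q$ to a unit cube. Every $P$ in the support of $\nu$ is then the sum of an affine function and a polynomial with bounded coefficients. Let $\varphi\ge1_Q$ be a smooth cutoff. The kernel of $G_\nu^*\varphi G_\nu$ is
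\[2\pi\iint\varphi(x)|\chi(\tau)|^2e^{i\tau((P-P')(x)+t-t')}\,d\tau\,dx.\]
Suppose that $|t|,|t'|\le H$, with $H\ge1$, and that $\|P-P'\|_Q\ge CH$. If the linear part of $P-P'$ has size at least $c\|P-P'\|_Q$, integrate by parts in $x$. Otherwise the constant term dominates, and we integrate by parts in $\tau$. In all cases the kernel is $O((1+\|P-P'\|_Q/H)^{-N-1})$. Schur's test then gives $A(\nu,Q,H)\le CH^{N+1}M(Q)$.

By $(2.9)$, the second supremum is therefore at most $C\lambda^{(N+1+\sigma)\epsilon-(\sigma+1)/2}$. We are free to choose $\epsilon$ after $\delta$, and hence after $N$. This proves $(2.3)$, and with it part 1 of Theorem 1.1.

\section{The proof of parts 2 and 3 of Theorem 1.1.}

For a positive rational number $\gamma$, choose positive integers $l,h$ with $\gamma=l/2h$, and put
\[g_\gamma(s)=s_1^{2h}+\dots+s_l^{2h}.\]
By homogeneity, $|\{g_\gamma<a\}|=ca^\gamma$. We bound Sobolev norms from below with the standard inequality
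\[\|\Delta_\delta^jv\|_{L^p}\le C\delta^\beta\|v\|_{L^p_\beta}\qquad(0<\beta<j),\tag{3.1}\]
where $\Delta_\delta v(x,u)=v(x,u+\delta)-v(x,u)$.

\subsection{The proof of part 2.}

Take $n=1$ and $\psi=z+xg_\sigma(y)$. Then $\Gamma_{x,u}=g_\sigma$, and $(1.2)$ holds because $a\mapsto a^\sigma$ is subadditive when $\sigma\le1$.

Let $a_0$ be small and fixed, and let $\delta\le a\le a_0$. Let $f$ be the indicator function of $\{g_\sigma(y)<a,\ |z|<2\delta\}$, so that $\|f\|_p^p=c\,a^\sigma\delta$. If $|x|<a_0\delta/a$ and $|u|<\delta$, then $Tf(x,u)\ge ca^\sigma$ and $Tf(x,u+4\delta)=0$.

Suppose that $T$ is bounded from $L^p$ to $L^p_\beta$. It suffices to consider $\beta<1$. By $(3.1)$,
\[a^\sigma(\delta^2/a)^{1/p}\le C\delta^\beta(a^\sigma\delta)^{1/p}.\]
Let $\delta\to0$. The choice $a=a_0$ gives $\beta\le1/p$, and the choice $a=\delta$ gives $\beta\le\sigma/p'$. These are the two upper edges of $\Delta_\sigma$.

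\subsection{The proof of part 3.}

Let $n\ge\sigma$ be an integer, and put $\gamma=\sigma-{1\over2}$ and $g=g_\gamma$. Write $y=(v,s)\in\R^n\times\R^l$, and define
\[\psi=z+\Theta^3+g(s)\Theta,\qquad\Theta=v_1-x_1-v_2x_2-\dots-v_nx_n.\]
Then
\[\Gamma_{x,u}(y)=-r\,(1,v_2,\dots,v_n),\qquad r=3\Theta^2+g(s).\]

We first check $(1.2)$, using $\Theta$ as a coordinate in place of $v_1$. The set of $(\Theta,s)$ with $r<a$ has measure $ca^\sigma$. If $|\zeta_1|\le2\epsilon$, the set in $(1.2)$ is contained in $\{r<3\epsilon\}$, and the estimate follows. If $|\zeta_1|>2\epsilon$, then $r$ is confined to an interval of length $2\epsilon$ on which $r\sim|\zeta_1|$. For each such $r$, each of $v_2,\dots,v_n$ is confined to an interval of length $C\epsilon/|\zeta_1|$. So the measure is at most
\[C\epsilon|\zeta_1|^{\sigma-1}(\epsilon/|\zeta_1|)^{n-1}\le C\epsilon^\sigma,\]
because $n\ge\sigma$.

Now let $f=e^{i\lambda z}$ on the part of a fixed large ball where $g(s)<\lambda^{-2/3}$, and let $f=0$ elsewhere. Put $b=\lambda^{-2\gamma/3}$, so that $\|f\|_2^2\sim b$. We have
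\[Tf(x,u)=e^{i\lambda u}\int_{\{g(s)<\lambda^{-2/3}\}}\iint e^{-i\lambda(\Theta^3+g(s)\Theta)}K\,d\Theta\,dv_2\cdots dv_n\,ds.\]
Let $K_0$ be the value of $K$ at $\Theta=0$. The integral in $\Theta$ equals
\[\lambda^{-1/3}\mathcal A(\lambda^{2/3}g(s))K_0+O(\lambda^{-2/3}),\qquad\mathcal A(a)=\int_\R e^{-i(t^3+at)}\,dt=2\pi3^{-1/3}\operatorname{Ai}(3^{-1/3}a).\]
To verify the error term, note that $K-K_0$ is $O(|\Theta|)$ and has a bounded derivative. Estimate its contribution trivially on $|\Theta|\le\lambda^{-1/3}$. On the complement, integrate by parts once, using that the phase has derivative of size at least $3\lambda\Theta^2$.

The Airy function is positive on $[0,\infty)$. So for large $\lambda$,
\[\operatorname{Re}\big(e^{-i\lambda u}Tf(x,u)\big)\ge c\lambda^{-1/3}b\]
on a fixed neighborhood of the origin. With $\delta=\pi/\lambda$, all the terms of $\Delta^j_\delta Tf$ then have the same sign in this real part. Hence $\|\Delta^j_\delta Tf\|_2\ge c\lambda^{-1/3}b$. If $T$ is bounded from $L^2$ to $L^2_\beta$ with $\beta>0$, then $(3.1)$ gives $\lambda^{-1/3}b\le C\lambda^{-\beta}b^{1/2}$. Letting $\lambda\to\infty$, we conclude that
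\[\beta\le{1+\gamma\over3}={2\sigma+1\over6}.\]
This proves part 3 of Theorem 1.1.

The simplest instance is $n=\sigma=2$, with $g(s)=|s|^2$ on $\R^3$. There each $\Gamma_{x,u}$ sends Lebesgue measure on $U$ to a measure with bounded density, just as a submersion would. A submersion would give a gain of one derivative, but this operator gains at most $5/6$. The reason is that on most of the support of $f$ the phase has no real critical point in $\Theta$, but has complex ones at distance $O(\lambda^{-1/3})$ from the real axis. Real sublevel sets do not detect them.

\section{References.}
\setlength{\parindent}{0pt}\setlength{\parskip}{0.3em}

[BGZZ] S. Basu, S. Guo, R. Zhang, P. Zorin-Kranich, {\it A stationary set method for estimating oscillatory integrals}, arXiv:2103.08844.

[BCR] J. Bochnak, M. Coste, M.-F. Roy, {\it Real algebraic geometry}, Springer, Berlin, 1998.

[Co] A. Comech, {\it Optimal regularity of Fourier integral operators with one-sided folds}, Comm. Partial Differential Equations {\bf 24} (1999), 1263--1281.

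[D] L. van den Dries, {\it Tame topology and o-minimal structures}, Cambridge University Press, 1998.

[G1] M. Greenblatt, {\it $L^p$ Sobolev regularity for a class of Radon and Radon-like transforms of various codimension}, arXiv:1803.09679.

[G2] M. Greenblatt, {\it $L^p$ Sobolev regularity of averaging operators over hypersurfaces and the Newton polyhedron}, J. Funct. Anal., doi:10.1016/j.jfa.2018.05.014.

[GPT] A. Greenleaf, M. Pramanik, W. Tang, {\it Oscillatory integral operators with homogeneous polynomial phases in several variables}, J. Funct. Anal. {\bf 244} (2007), 444--487.

[GS1] A. Greenleaf, A. Seeger, {\it Fourier integral operators with fold singularities}, J. Reine Angew. Math. {\bf 455} (1994), 35--56.

[GS2] A. Greenleaf, A. Seeger, {\it Fourier integral operators with cusp singularities}, Amer. J. Math. {\bf 120} (1998), 1077--1119.

[GS3] A. Greenleaf, A. Seeger, {\it Oscillatory and Fourier integral operators with degenerate canonical relations}, arXiv:math/0205105.

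[Gr] P. T. Gressman, {\it Rank and regularity for averages over submanifolds}, arXiv:0802.0428.

[Gu] L. Guth, {\it A restriction estimate using polynomial partitioning}, J. Amer. Math. Soc. {\bf 29} (2016), 371--413.

[H] L. H\"ormander, {\it Oscillatory integrals and multipliers on $FL^p$}, Ark. Mat. {\bf 11} (1973), 1--11.

[LT] J. Lang, W. Tang, {\it Decay rates for $(2+1)$-dimensional oscillatory integral operators with homogeneous polynomial phases}, arXiv:2608.06178.

[PhS1] D. H. Phong, E. M. Stein, {\it Models of degenerate Fourier integral operators and Radon transforms}, Ann. of Math. {\bf 140} (1994), 703--722.

[PhS2] D. H. Phong, E. M. Stein, {\it The Newton polyhedron and oscillatory integral operators}, Acta Math. {\bf 179} (1997), 105--152.

[PrS] M. Pramanik, A. Seeger, {\it $L^p$-Sobolev estimates for a class of integral operators with folding canonical relations}, arXiv:1909.04173.

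[Se1] A. Seeger, {\it Degenerate Fourier integral operators in the plane}, Duke Math. J. {\bf 71} (1993), 685--745.

[Se2] A. Seeger, {\it Radon transforms and finite type conditions}, J. Amer. Math. Soc. {\bf 11} (1998), 869--897.

[V] A. N. Varchenko, {\it Newton polyhedra and estimation of oscillating integrals}, Funct. Anal. Appl. {\bf 10} (1976), 175--196.

[W] R. Wongkew, {\it Volumes of tubular neighbourhoods of real algebraic varieties}, Pacific J. Math. {\bf 159} (1993), 177--184.

[X] S. Xu, {\it Sharp decay estimates for $(2+1)$-dimensional oscillatory integral operators via Newton height}, arXiv:2607.16185.

\end{document}
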